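\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

\title{Realizing classifiable C$^*$-algebras by twisting of amenable groups}
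\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every unital simple separable nuclear C$^*$-algebra with a unique tracial state and the UCT becomes a twisted group C$^*$-algebra of an amenable group after tensoring with the universal UHF algebra. Without tensoring, we determine exactly which classifiable monotracial algebras come from torsion-free divisible locally nilpotent groups. The proof relies on a rational Kan--Thurston theorem within the class of locally nilpotent groups.
\end{abstract}

\section*{Introduction}

Twisting the product of a group algebra by a $2$-cocycle is one of the oldest sources of simple C$^*$-algebras. For the noncommutative tori the twist leaves the $K$-groups unchanged and moves their pairing with the trace, as was found by Rieffel, Pimsner and Voiculescu, and Elliott~\cite{Rie,PV,Ell}. Mathai~\cite{Mat} extended the formula for the trace to many other groups. Chakraborty and Yamashita~\cite{CY} explained it as the monodromy of the Gauss--Manin connection: under a twist by the exponential of a real class $c\in H^2(G;\R)$, pairings with cyclic cocycles change by the cup product with the exponential of $c$. A main reason to compute such pairings is that, by the classification theorem~\cite{GLN,EGLN,TWW,CETWW}, the $K$-groups and their pairing with traces determine the algebra.

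This paper is about the inverse problem. We ask: (1) which $K$-groups and trace pairings can be produced by twisting, and (2) which classifiable C$^*$-algebras are twisted group algebras. If groups are replaced by groupoids, the answer of Li~\cite{Li} is that all of them occur. For groups, the results known to us go from a given family to its invariants. Examples are the crystallographic groups $\Z^2\rtimes F$~\cite{ELPW} and the finitely generated nilpotent groups~\cite{EM,EG,EV}. The invariants in such families are very special. For a torus, for instance, $K$-theory is an exterior algebra, $K_0$ and $K_1$ have the same rank, and the values of the trace satisfy Pfaffian relations.

We prove that, for algebras with a unique trace, no restriction survives rationally. Let $\cQ$ be the universal UHF algebra. \emph{If $A$ is unital, simple, separable and nuclear, satisfies the UCT and has a unique tracial state, then $A\otimes\cQ$ is a twisted group C$^*$-algebra of an amenable group} (Theorem~\ref{thm:uhf}). The group depends only on the ranks of $K_0(A)$ and $K_1(A)$. Thus all of these algebras with given ranks lie in one family of cocycle deformations of the kind studied in~\cite{CY}.

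We also obtain an exact answer for a natural class of torsion-free groups. \emph{A classifiable algebra $A$ with unique trace $\tau$ is a twisted group algebra of a torsion-free divisible locally nilpotent group if and only if $K_1(A)$ and $K_0(A)/\Z[1]$ are rational vector spaces and $\tau(K_0(A))\neq\Z$} (Theorem~\ref{thm:rational-groups}). The last condition is necessary for every group, so the factor $\cQ$ in the first result cannot simply be dropped. We do not settle the integral problem for arbitrary amenable groups, and we do not treat algebras with several traces.

The main difficulty is to prescribe the homology of an amenable group. The theorem of Kan and Thurston~\cite{KT} gives a group with the homology of any connected space, but its proofs use amalgamated free products~\cite{KT,BDH}, which destroy amenability and hence nuclearity. We need a space in which all cup products vanish, since otherwise the higher terms of the exponential would add unwanted values to the trace. Our solution is to start from Quillen's differential graded Lie model of the space~\cite{Qui}, and to consider the closed polynomial differential forms with values in it. They form an ordinary Lie algebra, which is locally nilpotent because forms of positive degree are nilpotent. Its semidirect product with the triangular polynomial vector fields has the homology of the given space. In this way \emph{every simply connected countable complex has the rational homology of a torsion-free locally nilpotent group} (Theorem~\ref{thm:KT} and Corollary~\ref{cor:KT}).

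Several ingredients have precedents. Lie algebras of closed forms with values in a differential graded Lie algebra appear in the work of Alekseev and \v{S}evera~\cite{AS}, and triangular polynomial vector fields were studied by Bavula~\cite{Bav}. Our way of killing homology with an unused variable is in the spirit of Mather's argument~\cite{Mather}. Locally nilpotent acyclic groups occur in the work of Berrick~\cite{Ber}. Recently Curda, Hua and Slutsky~\cite{CHS} used amenable acyclic groups to find torsion-free groups which are not C$^*$-superrigid.

The paper is organized as follows. Section~\ref{sec:prelim} collects the results we quote. In Section~\ref{sec:homology} we construct locally nilpotent groups with prescribed homology. In Section~\ref{sec:simple} we modify them, without changing homology, so that every nontrivial twist becomes classifiable. Section~\ref{sec:range} computes the pairing and contains the main theorems. In Section~\ref{sec:examples} we look at rational homology spheres, whose twisted algebras are AF.

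\section{Preliminaries}\label{sec:prelim}

All groups are countable and discrete, and $H_*(G)$ is integral homology. Lie algebras, differential forms and their tensor products are taken over $\Q$.

\subsection{Twisted group algebras}

For a normalized $\T$-valued $2$-cocycle $\sigma$ on $G$, we write $C^*(G,\sigma)$ for the reduced twisted group algebra. It is generated by unitaries with $u_gu_h=\sigma(g,h)u_{gh}$, and it has a faithful tracial state $\tau$ with $\tau(u_g)=0$ for $g\neq e$. If $G$ is amenable, it is universal for these relations, is nuclear, and satisfies the UCT~\cite{EG}.

Since $\T$ is divisible, $H^2(G;\T)=\Hom(H_2(G),\T)$. Commuting elements $g,h$ define a homomorphism $\Z^2\to G$, hence a \emph{torus class} $g\wedge h\in H_2(G)$. The value of $[\sigma]$ on this class is the scalar $u_gu_hu_g^*u_h^*$.

\begin{lemma}\label{lem:trace}
\textup{(i)} Let $T$ be a tracial state on a unital C$^*$-algebra. If $w_1,w_2,\dots$ are unitarily conjugate unitaries with $T(w_i^*w_j)=0$ for $i\neq j$, then $T(w_1)=0$.

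\textup{(ii)} If $G$ is amenable and $\tau$ is the only tracial state of $C^*(G,\sigma)$, then this algebra is simple.
\end{lemma}

\begin{proof}
For (i), the $w_i$ are orthonormal in $L^2(T)$ and have the same inner product with $1$, so Bessel's inequality applies. For (ii), amenability gives a state on any nonzero quotient which is invariant under all $\Ad u_g$. Such a state is tracial, so it pulls back to $\tau$, which is faithful.
\end{proof}

\subsection{$K$-theory of twisted crossed products}

Let $G$ be torsion-free and amenable, and let $D$ be a separable $G$-C$^*$-algebra. The twisted crossed product $D\rtimes_\sigma G$ is stably isomorphic to an ordinary crossed product of $D\otimes\mathcal{K}$~\cite{PR}. The Baum--Connes conjecture with coefficients~\cite{HK} and the skeleton filtration of $BG$~\cite{Kas} therefore give a convergent spectral sequence
\begin{equation}\label{eq:ss}
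E^2_{pq}=H_p(G;K_q(D))\Longrightarrow K_{p+q}(D\rtimes_\sigma G).
\end{equation}
It is natural for equivariant homomorphisms and for inclusions of subgroups. Its edge map is induced by the inclusion of $D$.

\begin{lemma}\label{lem:ss}
Suppose that $G$ is torsion-free and amenable, and that $H_p(G)$ is a rational vector space for every $p\geq1$. Put $B=C^*(G,\sigma)$. Then $K_1(B)$ and $K_0(B)/\Z[1]$ are rational vector spaces. If moreover $H_p(G)=0$ for $p\neq0,2,3$, then $K_1(B)\simeq H_3(G)$, and there is an exact sequence
\[
0\to\Z[1]\to K_0(B)\xrightarrow{\ \pi\ }H_2(G)\to0.
\]
\end{lemma}

\begin{proof}
Take $D=\C$ in \eqref{eq:ss}. A homomorphism from a rational vector space to $\Z$ is zero, and one between rational vector spaces is $\Q$-linear. Hence no differential hits the column $p=0$, and the other columns stay rational on every page. Extensions and increasing unions of rational vector spaces are again rational, which proves the first claim. Under the additional assumption, the only possible differential is $H_3(G)\to H_0(G)$, and it vanishes.
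\end{proof}

For $G=\Z^2=\langle g,h\rangle$ we get a similar exact sequence with $H_2(\Z^2)\simeq\Z$. By the computation of the trace on rotation algebras~\cite{Rie,PV,Ell}, a class $x$ with $\pi(x)=g\wedge h$ satisfies
\begin{equation}\label{eq:torus}
e^{2\pi i\tau(x)}=(u_gu_hu_g^*u_h^*)^{\pm1}.
\end{equation}

\subsection{Classification and $\cZ$-stability}

We call a C$^*$-algebra \emph{classifiable} if it is unital, simple, separable, nuclear and $\cZ$-stable, and satisfies the UCT. Here $\cZ$ is the Jiang--Su algebra. We use the following case of the classification theorem.

\begin{theorem}[\cite{GLN,EGLN,TWW,CETWW}]\label{thm:class}
Two classifiable C$^*$-algebras, each with a unique tracial state, are isomorphic if and only if their $K_1$-groups are isomorphic and there is an isomorphism of their $K_0$-groups preserving the class of the unit and the pairing with the trace.
\end{theorem}

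We also need three sufficient conditions for a separable C$^*$-algebra to be $\cZ$-stable.
\begin{itemize}
\item[(Z1)] It is unital, simple, infinite dimensional, and of finite nuclear dimension~\cite{Win}.
\item[(Z2)] It is a $C(Y)$-algebra with $\cZ$-stable fibers, where $Y$ is compact metrizable and of finite covering dimension~\cite[Theorem 4.6]{HRW}.
\item[(Z3)] It is a sequential inductive limit of $\cZ$-stable algebras~\cite{TW}.
\end{itemize}

\subsection{Rational groups}

By a \emph{rational group} we mean a torsion-free divisible locally nilpotent group. Such groups are amenable. The Mal'cev correspondence $\fg\mapsto G=\exp\fg$ identifies them with the locally nilpotent Lie algebras of countable dimension over $\Q$. There is a natural isomorphism
\begin{equation}\label{eq:nomizu}
H_p(G)\simeq H_p(\fg)\qquad(p\geq1)
\end{equation}
with Chevalley--Eilenberg homology. For finite dimensional $\fg$, this is Nomizu's theorem~\cite{Nom,Pic} together with the fact that $H_p(G)$ is a rational vector space~\cite{HMR}. The general case follows by taking direct limits.

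For a differential graded (dg) Lie algebra $\fk$ in homological degrees $\geq0$, we write $C_*(\fk)=\Sym(\fk[1])$ for the Chevalley--Eilenberg complex, and $H_*(\fk)$ for its homology. In characteristic zero, a quasi-isomorphism of such dg Lie algebras induces an isomorphism on $H_*$.

\section{Locally nilpotent groups with prescribed homology}\label{sec:homology}

\subsection{Triangular vector fields}

Put $\cO=\Q[x_1,x_2,\dots]$, and let $\Omega^*$ be the algebra of polynomial differential forms in these variables. By the Poincar\'e lemma, $\Q\to\Omega^*$ is a quasi-isomorphism. Consider the Lie algebra of vector fields
\[
\fa=\bigoplus_{j\geq1}\Q[x_{j+1},x_{j+2},\dots]\,\partial_j,\qquad\partial_j=\partial/\partial x_j.
\]
It acts on $\Omega^*$ by Lie derivatives. The summands with $j\leq m$ form an ideal $\fa_{\leq m}$. Those with $j>m$ form a subalgebra $\fa_{>m}$, which is a copy of $\fa$ in the variables $x_{m+1},x_{m+2},\dots$. We have $\fa=\fa_{>m}\ltimes\fa_{\leq m}$.

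Let us call an $\fa$-module \emph{finitary} if each of its vectors is annihilated by all but finitely many $\partial_k$. A \emph{function module} is a finitary module $E$ which is also an $\cO$-module, in such a way that
\[
D(fe)=D(f)e+fD(e)\qquad(D\in\fa,\ f\in\cO,\ e\in E).
\]
Each $\Omega^i$ is a function module. The tensor product of a function module and a finitary module is a function module, with $\cO$ acting on the first factor.

\begin{lemma}\label{lem:null}
If $E$ is a function module, then $H_*(\fa;E)=0$.
\end{lemma}

\begin{proof}
Let $z$ be a cycle, written as a finite sum of terms $D_1\wedge\dots\wedge D_p\otimes e$. Choose $k$ so that none of the $D_i$ involves $x_k$ or $\partial_k$, and $\partial_k$ annihilates every $e$ which occurs. Let $x_kz$ be the chain obtained by multiplying the coefficients by $x_k$. It is a cycle because $D_i(x_k)=0$. Since $[\partial_k,D_i]=0$, we have $\partial_k\cdot(x_kz)=z$. A Lie algebra acts trivially on its own homology with any coefficients, so $z$ is a boundary.
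\end{proof}

\begin{lemma}\label{lem:discard}
Let $\fk$ be a dg Lie algebra in degrees $\geq0$ with a finitary action of $\fa$ by derivations. Suppose that $\fk=\fk'\oplus E$ as graded $\fa$-modules, where $\fk'$ is a dg Lie subalgebra and each $E_q$ is a function module. Then $H_*(\fa\ltimes\fk')\to H_*(\fa\ltimes\fk)$ is an isomorphism.
\end{lemma}

\begin{proof}
The complex $C_*(\fa\ltimes\fk)$ is the total complex of the first quadrant double complex $C_*(\fa;C_*(\fk))$, and similarly for $\fk'$. As a graded $\fa$-module,
\[
C_*(\fk)/C_*(\fk')=\bigoplus_{b\geq1}\Sym^b(E[1])\otimes C_*(\fk').
\]
In characteristic zero $\Sym^b(E[1])$ is a direct summand of $E[1]^{\otimes b}$. So each homogeneous component of the quotient is a direct summand of a function module. By Lemma~\ref{lem:null} the quotient double complex is exact in the $\fa$-direction, and its total complex is acyclic.
\end{proof}

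\begin{proposition}\label{prop:acyclic}
We have $H_p(\fa)=0$ for $p\geq1$.
\end{proposition}

\begin{proof}
Under the adjoint action and multiplication by $\Q[x_{m+1},x_{m+2},\dots]$, the ideal $\fa_{\leq m}$ is a function module for $\fa_{>m}$. Lemma~\ref{lem:discard} with $\fk=\fa_{\leq m}$ and $\fk'=0$ shows that $\fa_{>m}\to\fa$ is an isomorphism on homology. Hence so is the retraction $\fa\to\fa_{>m}$. Any cycle of positive degree lies in $C_*(\fa_{\leq m})$ for some $m$, and the retraction sends it to zero.
\end{proof}

\subsection{Closed forms with values in a dg Lie algebra}

Let $\lambda$ be a dg Lie algebra of countable dimension, concentrated in homological degrees $\geq1$. The tensor product $L=\Omega^*\otimes\lambda$ is a dg Lie algebra with
\[
L_q=\bigoplus_{i\geq0}\Omega^i\otimes\lambda_{i+q},
\]
and $\fa$ acts on it through the first factor. Let $\fn$ be the space of cycles in $L_0$. This is an ordinary Lie algebra, and we put
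\[
\fg_\lambda=\fa\ltimes\fn.
\]
We say that an element of $\fg_\lambda$ \emph{involves only the first $m$ variables} if it is expressed in terms of $x_j$, $dx_j$ and $\partial_j$ with $j\leq m$.

\begin{lemma}\label{lem:locnil}
The Lie algebra $\fg_\lambda$ is locally nilpotent.
\end{lemma}

\begin{proof}
Let $S$ be a finite subset of $\fa\cup\fn$, involving only the first $m$ variables. Give $x_j$ and $dx_j$ a weight $w_j$, and $\partial_j$ the weight $-w_j$. Choose the positive integers $w_m,w_{m-1},\dots,w_1$ in this order, so large that every monomial of every vector field in $S$ has negative weight. Let $C\geq0$ bound the weights of the monomials occurring in $S\cap\fn$.

Consider an iterated bracket of $r$ elements of $S$, of which $s$ belong to $\fn$. Since $\lambda$ is in degrees $\geq1$, every element of $\fn$ is a sum of forms of positive degree. So the bracket vanishes if $s>m$. If $s\leq m$, all of its monomials have weight at most $mC-(r-m)$. But no monomial has weight less than $-\max_jw_j$. Thus all brackets vanish when $r$ is large.
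\end{proof}

\begin{theorem}\label{thm:KT}
There is an isomorphism $H_*(\fg_\lambda)\simeq H_*(\lambda)$.
\end{theorem}

\begin{proof}
Put $L^+=\fn\oplus\bigoplus_{q\geq1}L_q$. This is an $\fa$-invariant dg Lie subalgebra of $L$, with the same homology as $L$ in degrees $\geq0$. By the Poincar\'e lemma the inclusion $\lambda=1\otimes\lambda\to L^+$ is a quasi-isomorphism, and $\fa$ acts trivially on its image. We thus have inclusions
\begin{equation}\label{eq:zigzag}
\fg_\lambda=\fa\ltimes\fn\longrightarrow\fa\ltimes L^+\longleftarrow\fa\times\lambda.
\end{equation}
The left one is an isomorphism on $H_*$ by Lemma~\ref{lem:discard}, since each $L_q$ is a function module. The right one is a quasi-isomorphism. Finally $H_*(\fa\times\lambda)=H_*(\lambda)$ by the K\"unneth formula and Proposition~\ref{prop:acyclic}.
\end{proof}

\begin{corollary}\label{cor:KT}
For every simply connected countable CW complex $X$, there is a rational group $G$ with $H_p(G)\simeq H_p(X;\Q)$ for all $p\geq1$.
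\end{corollary}

\begin{proof}
By Quillen's theorem~\cite{Qui}, we have $H_*(X;\Q)\simeq H_*(\lambda)$ for some $\lambda$ as above. Take $G=\exp\fg_\lambda$ and use \eqref{eq:nomizu}.
\end{proof}

\subsection{Wedges of spheres}\label{sec:wedge}

Fix rational vector spaces $V$ and $W$ of at most countable dimension. From now on $\lambda$ is the free graded Lie algebra on $V$ in degree $1$ and $W$ in degree $2$, with zero differential. Its homology is $\Q$, $V$ and $W$ in degrees $0$, $2$ and $3$ respectively, and zero otherwise. We write $\fg=\fg_\lambda$ and $G=\exp\fg$. Denoting the closed $j$-forms by $\Omega^j_{\mathrm{cl}}$, we have
\[
\fn=\bigoplus_{j\geq1}\Omega^j_{\mathrm{cl}}\otimes\lambda_j,\qquad\lambda_1=V.
\]

Replacing closed $1$-forms by their primitives gives a central extension. Namely, put
\[
\tilde\fn=(\cO\otimes V)\oplus\bigoplus_{j\geq2}\Omega^j_{\mathrm{cl}}\otimes\lambda_j,
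\]
and let $p\colon\tilde\fn\to\fn$ be $d\otimes1$ on the first summand and the identity on the others. For $a,b\in\tilde\fn$, the bracket $[pa,pb]$ lies in the summands with $j\geq2$. Taking it as the definition of $[a,b]$ makes $\tilde\fn$ a Lie algebra on which $\fa$ acts by derivations. Then $\tilde\fg=\fa\ltimes\tilde\fn$ is a central extension of $\fg$ by $V=1\otimes V$, and
\begin{equation}\label{eq:heis}
[\partial_k,f\otimes v]=\partial_k(f)\otimes v\qquad(f\in\cO,\ v\in V).
\end{equation}
The group $\tilde G=\exp\tilde\fg$ is a central extension of $G$ by $V$. Let $\omega_0\colon G\times G\to V$ be a normalized cocycle for it. For $\chi\in\Hom(V,\T)$ we put $\omega_\chi=\chi\circ\omega_0$.

\begin{proposition}\label{prop:wedge}
We have $H_3(G)\simeq W$, and $H_p(G)=0$ for $p\neq0,2,3$. The class of $\omega_0$ defines an isomorphism $H_2(G)\to V$, and every element of $H_2(G)$ is a torus class.
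\end{proposition}

\begin{proof}
The first sentence follows from Theorem~\ref{thm:KT}. For $v\in V$, the elements $\partial_1$ and $dx_1\otimes v$ commute in $\fg$, so $z_v=\partial_1\wedge(dx_1\otimes v)$ is a $2$-cycle. In $C_*(\fa\ltimes L^+)$, the chain $\partial_1\wedge(x_1\otimes v)$ has boundary $\pm z_v\pm(1\otimes v)$. By \eqref{eq:zigzag}, the map $v\mapsto[z_v]$ is therefore an isomorphism $V\to H_2(\fg)$.

By naturality of \eqref{eq:nomizu}, the torus classes $\exp(\partial_1)\wedge\exp(dx_1\otimes v)$ give an isomorphism $V\to H_2(G)$. The value of $[\omega_0]$ on such a class is the commutator of lifts to $\tilde G$, which is $v$ by \eqref{eq:heis}.
\end{proof}

\section{Making every twist classifiable}\label{sec:simple}

The algebras $C^*(G,\omega_\chi)$ need not be simple, since $\omega_0$ does not see the forms of degree $\geq2$. We correct this by letting finite dimensional pieces of $\fg$ act on unused variables.

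\subsection{Shifted embeddings}\label{sec:shift}

Let $\fh\subset\fg$ be a finite dimensional subalgebra, involving only the first $m$ variables. Then $\fh$ intersects $\fa_{>m}$ trivially, and the preimage of $\fh$ in $\tilde\fg$ commutes with $\fa_{>m}$. By Birkhoff's theorem~\cite{Bir}, $\fh$ embeds in a Lie algebra of strictly triangular matrices. So for some $r$ there is an injective homomorphism
\[
\rho\colon\fh\to\operatorname{span}\{x_j\partial_i\mid m<i<j\leq m+r\}\subset\fa_{>m}.
\]
We call the injective homomorphism
\[
\varphi\colon\fh\to\fg,\qquad\varphi(X)=X+\rho(X),
\]
a \emph{shifted embedding}, and use the same letter for the corresponding map of groups.

\begin{lemma}\label{lem:same}
The map $\varphi$ and the inclusion induce the same map $H_*(\fh)\to H_*(\fg)$.
\end{lemma}

\begin{proof}
Both maps factor through the subalgebra $\fh\times\fa_{>m}$, by sections of its projection onto $\fh$. This projection is an isomorphism on homology by Proposition~\ref{prop:acyclic}.
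\end{proof}

Let $M$ be the span of $\partial_{m+1},\dots,\partial_{m+r}$. We identify its dual $M^*$ with the linear forms in $x_{m+1},\dots,x_{m+r}$. For $v\in V$, let $\fh(\varphi,v)$ be the subalgebra of $\fg$ generated by $\varphi(\fh)$, by $M$, and by the elements $d\ell\otimes v$ for $\ell\in M^*$. It is finite dimensional by Lemma~\ref{lem:locnil}.

\begin{lemma}\label{lem:vanish}
Suppose that $\chi$ is nontrivial on $\Q v$, and let $K$ be a subgroup of $G$ containing $\exp\fh(\varphi,v)$. Then every tracial state $T$ on $C^*(K,\omega_\chi)$ satisfies $T(u_{\varphi(h)})=0$ for $e\neq h\in\exp\fh$.
\end{lemma}

\begin{proof}
We regard $u$ as a unitary representation of the preimage of $K$ in $\tilde G$, in which $V$ acts by $\chi$. Write $h=\exp X$, and let $g$ be a lift of $\varphi(h)=\exp(X)\exp(\rho(X))$. Lifts of $\exp X$ centralize $M$, and the adjoint action of $\rho(\fh)$ on $M$ is faithful and nilpotent. Hence $\Ad g$ restricts to a linear automorphism $\gamma\neq1$ of $M$. Choose $\ell\in M^*$ such that $\mu=\ell-\ell\circ\gamma$ is nonzero.

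For $s\in\Z$ put $b_s=\exp(s\ell\otimes v)\in\tilde G$ and $g_s=b_sgb_s^{-1}$. For $D\in M$, the relation \eqref{eq:heis} gives $\Ad(b_s)D=D-s\ell(D)v$, and therefore
\[
\Ad(g_s)D=\gamma D+s\mu(D)v.
\]
If $s\neq t$, the element $k=g_s^{-1}g_t$ thus satisfies $\Ad(k)D=D+(t-s)\mu(D)v$. This means that
\[
u_ku_{\exp D}u_k^*=\chi\bigl((t-s)\mu(D)v\bigr)\,u_{\exp D}.
\]
Since $\mu$ maps $M$ onto $\Q$, we can choose $D$ so that this scalar is not $1$. Then $u_k$ is unitarily conjugate to a different multiple of itself, so $T(u_k)=0$. Lemma~\ref{lem:trace}(i), applied to the unitaries $u_{g_s}$, now gives $T(u_g)=0$.
\end{proof}

\subsection{Passing to the limit}

\begin{proposition}\label{prop:limit}
There is a rational group $G_{V,W}$ with the following properties.
\begin{enumerate}
\item[\textup{(i)}] $H_2(G_{V,W})\simeq V$, $H_3(G_{V,W})\simeq W$, and $H_p(G_{V,W})=0$ for $p\neq0,2,3$.
\item[\textup{(ii)}] Every element of $H_2(G_{V,W})$ is a torus class.
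\item[\textup{(iii)}] If $\sigma$ is not a coboundary, then $C^*(G_{V,W},\sigma)$ is simple and has a unique tracial state.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $v_1,v_2,\dots$ be a sequence spanning $V$. We choose inductively an increasing sequence of finite dimensional subalgebras $\fh_n$ with union $\fg$, together with shifted embeddings $\varphi_n$ of $\fh_n$, so that
\begin{enumerate}
\item[(a)] $\fh_{n+1}$ contains $\fh_n(\varphi_n,v_i)$ for $i\leq n$, and
\item[(b)] $\varphi_n$ and the inclusion induce the same map $H_*(\fh_n)\to H_*(\fh_{n+1})$.
\end{enumerate}
Condition (b) can be met because $H_*(\fh_n)$ is finite dimensional, and the two maps agree in $H_*(\fg)$ by Lemma~\ref{lem:same}. Put $K_n=\exp\fh_n$, and define
\[
G_{V,W}=\varinjlim\,(K_n,\varphi_n).
\]
The connecting maps are injective, so this is a rational group.

By (b) and \eqref{eq:nomizu}, we have $H_*(G_{V,W})=\varinjlim H_*(K_n)=H_*(G)$, compatibly with the maps from each $H_*(K_n)$. Two commuting elements of $G$ lie in some $K_n$, and their images in $G_{V,W}$ still commute. So (i) and (ii) follow from Proposition~\ref{prop:wedge}.

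For (iii), let $\chi\neq1$ be the character of $V$ corresponding to $[\sigma]$. It is nontrivial on $\Q v_i$ for some $i$. The restrictions of $\sigma$ and of $\omega_\chi$ to $K_{n+1}$ define the same character of $H_2(K_{n+1})$, so they are cohomologous. By (a) and Lemma~\ref{lem:vanish}, any tracial state on $C^*(G_{V,W},\sigma)$ vanishes on $u_g$ for $e\neq g\in\varphi_n(K_n)$, as soon as $n\geq i$. These subgroups exhaust $G_{V,W}$, so the state is $\tau$. Simplicity follows from Lemma~\ref{lem:trace}(ii).
\end{proof}

\subsection{$\cZ$-stability}

The next statement is a counterpart, for rational groups, of the theorem of Enstad and Vilalta~\cite{EV} on finitely generated nilpotent groups. We prove it by decomposing over the twisted center, following the inductive scheme of~\cite{EM}.

\begin{proposition}\label{prop:Z}
If $K$ is a rational group and $\sigma$ is not a coboundary, then $C^*(K,\sigma)$ is $\cZ$-stable.
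\end{proposition}

\begin{proof}
The group $K$ is an increasing union of rational groups of finite dimension, and the character $[\sigma]$ of $H_2(K)$ is nontrivial on all but finitely many of them. By (Z3) we may assume that $K$ has finite dimension $h$. We use induction on $h$.

Let $Z_\sigma$ be the group of central elements $z\in K$ for which $u_z$ is central. The commutator $u_zu_gu_z^*u_g^*$ is a bicharacter on $Z(K)\times K/[K,K]$, and both factors are rational vector spaces. So its values at $(z^{1/n},g)$ and at $(z,g^{1/n})$ agree. It follows that $Z_\sigma$ is a $\Q$-subspace of $Z(K)$.

Suppose that $Z_\sigma$ is nontrivial. The $u_z$ for $z\in Z_\sigma$ generate a central copy of $C(\widehat{Z_\sigma})$, and the solenoid $\widehat{Z_\sigma}$ has finite covering dimension. The fiber at any point is obtained by setting these unitaries equal to scalars. It is thus of the form $C^*(K/Z_\sigma,\sigma')$, where the pullback of $\sigma'$ is cohomologous to $\sigma$. In particular $\sigma'$ is not a coboundary. As $K/Z_\sigma$ is a rational group of smaller dimension, the induction hypothesis and (Z2) apply.

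Suppose now that $Z_\sigma$ is trivial. In a torsion-free nilpotent group, finite conjugacy classes are central. So $K$ has no nontrivial finite $\sigma$-regular conjugacy class, and for nilpotent groups this implies that $C^*(K,\sigma)$ is simple~\cite{Pac}. It is infinite dimensional since $K$ is nontrivial. By (Z1) it remains to bound its nuclear dimension.

Write $K$ as an increasing union of finitely generated subgroups $F$ of Hirsch length $h$. Choose a central extension $\tilde F$ of $F$ by $H_2(F)$ whose class induces the identity of $H_2(F)$. Then $C^*(F,\sigma)$ is a quotient of $C^*(\tilde F)$. The group $\tilde F$ is finitely generated and nilpotent, of Hirsch length at most $h+\binom h2$. By the theorem of Eckhardt and McKenney~\cite{EM}, the nuclear dimension of the C$^*$-algebra of such a group is bounded by a function of the Hirsch length alone. This bound passes to quotients and to inductive limits.
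\end{proof}

\section{Range of the pairing}\label{sec:range}

\subsection{Computing the invariant}

For $\chi\in\Hom(V,\T)$, put
\[
V_\chi=\{(r,v)\in\R\times V\mid e^{2\pi ir}=\chi(v)\}.
\]

\begin{proposition}\label{prop:pairing}
Let $K$ be either the group $G$ of Section~\textup{\ref{sec:wedge}} or the group $G_{V,W}$, and let $[\sigma]$ correspond to $\chi\in\Hom(V,\T)$. Then $K_1(C^*(K,\sigma))\simeq W$. Moreover there is an isomorphism $K_0(C^*(K,\sigma))\simeq V_\chi$ which sends $[1]$ to $(1,0)$ and identifies $\tau$ with the first coordinate.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:ss} gives $K_1$, and a surjection $\pi\colon K_0\to V$ with kernel $\Z[1]$. So there is a character $\chi'$ of $V$ such that $e^{2\pi i\tau(x)}=\chi'(\pi(x))$ for all $x\in K_0$.

Every nonzero $v\in V$ is a torus class, and the corresponding subgroup is isomorphic to $\Z^2$. Naturality of \eqref{eq:ss} and the formula \eqref{eq:torus} give $\chi'(v)=\chi(v)^{\pm1}$. A group is not the union of two proper subgroups, so either $\chi'=\chi$ or $\chi'=\chi^{-1}$. Replacing $\pi$ by $-\pi$ if necessary, we may assume that $\chi'=\chi$. Then $x\mapsto(\tau(x),\pi(x))$ is a map from $K_0$ to $V_\chi$ which is bijective on the subgroups $\Z$ and on the quotients $V$. Hence it is an isomorphism.
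\end{proof}

If $\chi=e^{2\pi ic}$ for a homomorphism $c\colon V\to\R$, then $V_\chi\simeq\Z\oplus V$, with
\begin{equation}\label{eq:linear}
[1]=(1,0),\qquad\tau(n,v)=n+c(v).
\end{equation}
This agrees with the exponential formula of~\cite{Mat,CY}, in which all terms of higher order now vanish.

\subsection{An obstruction}

The following is a standard use of the determinant of de la Harpe and Skandalis~\cite{HS}.

\begin{proposition}\label{prop:obstruction}
Let $K$ be any group. If $C^*(K,\sigma)$ is classifiable, then $\tau(K_0(C^*(K,\sigma)))\neq\Z$. In particular, $\cZ$ is not a twisted group algebra.
\end{proposition}

\begin{proof}
Put $B=C^*(K,\sigma)$. If $\sigma$ were a coboundary, then $B\simeq C^*_r(K)$ would be nuclear, so $K$ would be amenable and $B$ would have a character. This is impossible for a classifiable algebra. Hence $[\sigma]$ takes a value $e^{2\pi i\theta}\neq1$ on $H_2(K)$. Representing the homology class by a surface, we get elements $g_j,h_j\in K$ such that
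\[
\prod_ju_{g_j}u_{h_j}u_{g_j}^*u_{h_j}^*=e^{2\pi i\theta}.
\]
For unitaries $a,b\in B$, the matrix $\diag(aba^*b^*,1,1)$ is the commutator of $\diag(a,a^*,1)$ and $\diag(b,1,b^*)$. Both of these lie in the identity component of the unitary group. The determinant associated with $\tau$ is a homomorphism from this component to $\R/\tau(K_0(B))$, and its value on $\diag(e^{2\pi i\theta},1,1)$ is the class of $\theta$. So the noninteger $\theta$ belongs to $\tau(K_0(B))$.
\end{proof}

\subsection{Twisted algebras of rational groups}

\begin{theorem}\label{thm:rational-groups}
Let $A$ be a classifiable C$^*$-algebra with a unique tracial state $\tau_A$. The following are equivalent.
\begin{enumerate}
\item[\textup{(1)}] $A\simeq C^*(K,\sigma)$ for a torsion-free divisible locally nilpotent group $K$ and a $2$-cocycle $\sigma$.
\item[\textup{(2)}] $V=K_0(A)/\Z[1]$ and $W=K_1(A)$ are rational vector spaces, and $\tau_A(K_0(A))\neq\Z$.
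\end{enumerate}
In this case one can take $K=G_{V,W}$. As $[\sigma]$ runs through the nontrivial classes in $H^2(G_{V,W};\T)$, the algebras $C^*(G_{V,W},\sigma)$ run through exactly those $A$ which satisfy \textup{(2)} with the given $V$ and $W$, up to isomorphism.
\end{theorem}

\begin{proof}
Condition (1) implies (2) by \eqref{eq:nomizu}, Lemma~\ref{lem:ss} and Proposition~\ref{prop:obstruction}.

Let $[\sigma]$ correspond to $\chi\neq1$. By Propositions~\ref{prop:limit} and~\ref{prop:Z}, the algebra $C^*(G_{V,W},\sigma)$ is classifiable and has a unique tracial state. Its invariant is given by Proposition~\ref{prop:pairing}, so it satisfies (2) with the given $V$ and $W$.

Now suppose that $A$ satisfies (2). The map $x\mapsto e^{2\pi i\tau_A(x)}$ descends to a character $\chi$ of $V$, and $\chi\neq1$ because $\tau_A(K_0(A))\neq\Z$. The map $x\mapsto(\tau_A(x),x+\Z[1])$ is an isomorphism $K_0(A)\to V_\chi$. It sends $[1]$ to $(1,0)$ and identifies $\tau_A$ with the first coordinate. So for $\sigma$ corresponding to $\chi$, Theorem~\ref{thm:class} gives $A\simeq C^*(G_{V,W},\sigma)$.
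\end{proof}

\subsection{Absorbing the universal UHF algebra}

To make the unit divisible, and to allow $V=0$, we add torsion by means of a Bernoulli shift. The $K$-theory of such shifts is studied in general in~\cite{CEKN}, but here the spectral sequence \eqref{eq:ss} is enough.

Let $P=\bigoplus_{n\geq2}(\Z/n)^2$, with the cocycle $\sigma_P$ given on the $n$-th summand by
\[
((a,b),(a',b'))\mapsto e^{2\pi ia'b/n}.
\]
Then $C^*(P,\sigma_P)=\bigotimes_nM_n(\C)=\cQ$. With $G$ as in Section~\ref{sec:wedge}, put
\[
N=P\times\bigoplus_{h\in G}P,\qquad\Gamma_{V,W}=N\rtimes G,
\]
where $G$ fixes the first factor and permutes the others by left translation. The group $\Gamma_{V,W}$ is amenable. The product $\sigma_N$ of the cocycles $\sigma_P$ is $G$-invariant. Hence for every homomorphism $c\colon V\to\R$ we get a cocycle on $\Gamma_{V,W}$ by
\begin{equation}\label{eq:sigma-c}
\sigma_c\bigl((a,g),(a',g')\bigr)=\sigma_N(a,g\cdot a')\,e^{2\pi i\,c(\omega_0(g,g'))}.
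\end{equation}
Writing $\chi=e^{2\pi ic}$, we have
\begin{equation}\label{eq:bernoulli}
C^*(\Gamma_{V,W},\sigma_c)=(\cQ\otimes\cQ^{\otimes G})\rtimes_{\omega_\chi}G=\cQ\otimes\bigl(\cQ^{\otimes G}\rtimes_{\omega_\chi}G\bigr).
\end{equation}

\begin{proposition}\label{prop:bernoulli}
The algebra $C^*(\Gamma_{V,W},\sigma_c)$ is classifiable, absorbs $\cQ$, and has a unique tracial state. Its $K_1$-group is $W$, and its $K_0$-group is $\Q\oplus V$, with $[1]=(1,0)$ and $\tau(q,v)=q+c(v)$.
\end{proposition}

\begin{proof}
Let $T$ be a tracial state. It agrees with $\tau$ on the UHF algebra $C^*(N,\sigma_N)$. Let $\gamma=(a,g)$ with $g\neq e$. Fix a nontrivial element of $P$, and denote its copy at the site $h\in G$ by $p_h$. The conjugates
\[
p_h\gamma p_h^{-1}=p_hp_{gh}^{-1}\gamma\qquad(h\in G)
\]
lie in one coset of $N$. There are infinitely many of them, since $G$ is infinite and $gh\neq h$. The unitaries attached to distinct elements of one coset of $N$ are orthogonal for $T$. So $T(u_\gamma)=0$ by Lemma~\ref{lem:trace}(i), and $T=\tau$. The algebra is then simple by Lemma~\ref{lem:trace}(ii). By \eqref{eq:bernoulli} it absorbs $\cQ$, hence also $\cZ$.

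The inclusion $\cQ\to\cQ\otimes\cQ^{\otimes G}$ of the first factor is $G$-equivariant, and it is an isomorphism on $K$-theory. By \eqref{eq:ss}, so is the induced inclusion
\[
\cQ\otimes C^*(G,\omega_\chi)\to C^*(\Gamma_{V,W},\sigma_c).
\]
This inclusion preserves the unit and the trace. The invariant is therefore obtained from Proposition~\ref{prop:pairing} and \eqref{eq:linear} by tensoring with $\Q$.
\end{proof}

\begin{theorem}\label{thm:uhf}
Let $A$ be a unital simple separable nuclear C$^*$-algebra which satisfies the UCT and has a unique tracial state. Then $A\otimes\cQ$ is isomorphic to a twisted group C$^*$-algebra of a countable amenable group. The group can be chosen to depend only on the ranks of $K_0(A)$ and $K_1(A)$.
\end{theorem}

\begin{proof}
The algebra $B=A\otimes\cQ$ is classifiable and has a unique tracial state $\tau_B$. Its $K$-groups are $K_*(A)\otimes\Q$. Put $W=K_1(B)$, choose a decomposition $K_0(B)=\Q[1]\oplus V$, and let $c$ be the restriction of $\tau_B$ to $V$. By Proposition~\ref{prop:bernoulli} and Theorem~\ref{thm:class}, we have $B\simeq C^*(\Gamma_{V,W},\sigma_c)$.
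\end{proof}

Recall from~\cite{CY} that an algebra graded by a group $\Gamma$ is deformed by a $2$-cocycle $\omega$ by multiplying the product of elements of degrees $g$ and $h$ by $\omega(g,h)$. Applied to $C^*(\Gamma,\sigma)$, this gives $C^*(\Gamma,\sigma\omega)$.

\begin{corollary}
Let $B_0$ and $B_1$ be classifiable C$^*$-algebras, each absorbing $\cQ$ and having a unique tracial state, such that $K_j(B_0)\simeq K_j(B_1)$ as groups for $j=0,1$. Then there are a grading of $B_0$ by an amenable group and a real $2$-cocycle $\omega$ on this group such that $B_1$ is the deformation of $B_0$ by $e^{i\omega}$. The deformations by $e^{it\omega}$ are classifiable for all $t\in\R$.
\end{corollary}

\begin{proof}
We can write $B_j\simeq C^*(\Gamma_{V,W},\sigma_{c_j})$ with the same $V$ and $W$. By \eqref{eq:sigma-c}, the pullback of $2\pi(c_1-c_0)\circ\omega_0$ to $\Gamma_{V,W}$ has the required properties.
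\end{proof}

\section{Twisted algebras of rational homology spheres}\label{sec:examples}

Take $V=\Q$ and $W=0$. Then $\lambda$ is spanned by an element $y$ of degree $1$ and by $[y,y]$. After rescaling,
\[
\fg=\fa\ltimes(\Omega^1_{\mathrm{cl}}\oplus\Omega^2_{\mathrm{cl}}),
\]
where the bracket of two closed $1$-forms is their wedge product. The groups $G$ and $G_{\Q,0}$ have the rational homology of $S^2$.

\begin{corollary}
For every nonzero $V$, each cocycle on the torsion-free group $G_{V,0}$ which is not a coboundary defines a simple AF algebra.
\end{corollary}

\begin{proof}
The $K_1$-group vanishes and $V_\chi$ is torsion-free. The group $\chi(V)$ is nontrivial and divisible, so the range of the trace is dense in $\R$. With the strict order defined by the trace, $V_\chi$ is thus a simple dimension group with a unique state~\cite{EHS}. The corresponding AF algebra is classifiable and has the same invariant, so Theorem~\ref{thm:class} applies.
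\end{proof}

\begin{example}
For irrational $\theta$ and $\chi(v)=e^{2\pi i\theta v}$, the twisted algebra of $G_{\Q,0}$ is the AF algebra with $K_0=\Z+\Q\theta\subset\R$. The AF twisted algebras of the crystallographic groups in~\cite{ELPW} are obtained by adjoining elements of finite order to $\Z^2$. Here the group has none.

More generally, let $1,\theta_1,\dots,\theta_n$ be rationally independent. A suitable twist of $G_{\Q^n,0}$ is the AF algebra with $K_0=\Z+\Q\theta_1+\dots+\Q\theta_n$. No products $\theta_i\theta_j$ are forced into the range of the trace, and $K_1$ vanishes. Replacing $W=0$ by $W=\Q^k$ adds a $K_1$-group of any rank while leaving the pairing unchanged.
\end{example}

\begin{remark}
We do not know whether the condition of Proposition~\ref{prop:obstruction} is the only obstruction for a classifiable algebra with a unique trace to be a twisted group algebra. A test case is the Effros--Shen algebra with $K_0=\Z+\Z\theta$. A group realizing it would have to be torsion-free, since an element of prime order $p$ gives a projection of trace $1/p$. The argument of Proposition~\ref{prop:pairing} would apply to a torsion-free amenable group with the integral homology of $S^2$, but the construction of Section~\ref{sec:homology} uses characteristic zero in an essential way.
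\end{remark}

\begin{thebibliography}{CETWW}
\small
\bibitem[AS]{AS} A. Alekseev and P. \v{S}evera, \emph{Equivariant cohomology and current algebras}, Confluentes Math. \textbf{4} (2012).
\bibitem[BDH]{BDH} G. Baumslag, E. Dyer and A. Heller, \emph{The topology of discrete groups}, J. Pure Appl. Algebra \textbf{16} (1980).
\bibitem[Bav]{Bav} V. V. Bavula, \emph{Lie algebras of triangular polynomial derivations and an isomorphism criterion for their Lie factor algebras}, Izv. Math. \textbf{77} (2013).
\bibitem[Ber]{Ber} A. J. Berrick, \emph{Two functors from abelian groups to perfect groups}, J. Pure Appl. Algebra \textbf{44} (1987).
\bibitem[Bir]{Bir} G. Birkhoff, \emph{Representability of Lie algebras and Lie groups by matrices}, Ann. of Math. \textbf{38} (1937).
\bibitem[CETWW]{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter, \emph{Nuclear dimension of simple C$^*$-algebras}, Invent. Math. \textbf{224} (2021).
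\bibitem[CEKN]{CEKN} S. Chakraborty, S. Echterhoff, J. Kranz and S. Nishikawa, \emph{$K$-theory of noncommutative Bernoulli shifts}, Math. Ann. \textbf{388} (2024).
\bibitem[CY]{CY} S. Chakraborty and M. Yamashita, \emph{Tracing cyclic homology pairings under twisting of graded algebras}, arXiv preprint (2017).
\bibitem[CHS]{CHS} J. Curda, S. Hua and R. Slutsky, \emph{C$^*$-algebras constructed using acyclic groups}, arXiv:2611.21817.
\bibitem[ELPW]{ELPW} S. Echterhoff, W. L\"uck, N. C. Phillips and S. Walters, \emph{The structure of crossed products of irrational rotation algebras by finite subgroups of $\mathrm{SL}_2(\Z)$}, J. Reine Angew. Math. \textbf{639} (2010).
\bibitem[EG]{EG} C. Eckhardt and E. Gillaspy, \emph{Irreducible representations of nilpotent groups generate classifiable C$^*$-algebras}, M\"unster J. Math. \textbf{9} (2016).
\bibitem[EM]{EM} C. Eckhardt and P. McKenney, \emph{Finitely generated nilpotent group C$^*$-algebras have finite nuclear dimension}, J. Reine Angew. Math. \textbf{738} (2018).
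\bibitem[EHS]{EHS} E. G. Effros, D. E. Handelman and C.-L. Shen, \emph{Dimension groups and their affine representations}, Amer. J. Math. \textbf{102} (1980).
\bibitem[Ell]{Ell} G. A. Elliott, \emph{On the $K$-theory of the C$^*$-algebra generated by a projective representation of a torsion-free discrete abelian group}, in: Operator algebras and group representations I, Pitman, 1984.
\bibitem[EGLN]{EGLN} G. A. Elliott, G. Gong, H. Lin and Z. Niu, \emph{On the classification of simple amenable C$^*$-algebras with finite decomposition rank, II}, arXiv:1507.03437.
\bibitem[EV]{EV} U. Enstad and E. Vilalta, \emph{$\cZ$-stability of twisted group C$^*$-algebras of nilpotent groups}, arXiv preprint (2025).
\bibitem[GLN]{GLN} G. Gong, H. Lin and Z. Niu, \emph{A classification of finite simple amenable $\cZ$-stable C$^*$-algebras, I, II}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{42} (2020).
\bibitem[HS]{HS} P. de la Harpe and G. Skandalis, \emph{D\'eterminant associ\'e \`a une trace sur une alg\`ebre de Banach}, Ann. Inst. Fourier \textbf{34} (1984).
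\bibitem[HK]{HK} N. Higson and G. Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. \textbf{144} (2001).
\bibitem[HMR]{HMR} P. Hilton, G. Mislin and J. Roitberg, \emph{Localization of nilpotent groups and spaces}, North-Holland, 1975.
\bibitem[HRW]{HRW} I. Hirshberg, M. R{\o}rdam and W. Winter, \emph{$C_0(X)$-algebras, stability and strongly self-absorbing C$^*$-algebras}, Math. Ann. \textbf{339} (2007).
\bibitem[KT]{KT} D. M. Kan and W. P. Thurston, \emph{Every connected space has the homology of a $K(\pi,1)$}, Topology \textbf{15} (1976).
\bibitem[Kas]{Kas} G. G. Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. \textbf{91} (1988).
\bibitem[Li]{Li} X. Li, \emph{Every classifiable simple C$^*$-algebra has a Cartan subalgebra}, Invent. Math. \textbf{219} (2020).
\bibitem[Mat]{Mat} V. Mathai, \emph{Heat kernels and the range of the trace on completions of twisted group algebras}, Contemp. Math. \textbf{398} (2006).
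\bibitem[Mr]{Mather} J. N. Mather, \emph{The vanishing of the homology of certain groups of homeomorphisms}, Topology \textbf{10} (1971).
\bibitem[Nom]{Nom} K. Nomizu, \emph{On the cohomology of compact homogeneous spaces of nilpotent Lie groups}, Ann. of Math. \textbf{59} (1954).
\bibitem[Pac]{Pac} J. A. Packer, \emph{Twisted group C$^*$-algebras corresponding to nilpotent discrete groups}, Math. Scand. \textbf{64} (1989).
\bibitem[PR]{PR} J. A. Packer and I. Raeburn, \emph{Twisted crossed products of C$^*$-algebras}, Math. Proc. Cambridge Philos. Soc. \textbf{106} (1989).
\bibitem[Pic]{Pic} P. F. Pickel, \emph{Rational cohomology of nilpotent groups and Lie algebras}, Comm. Algebra \textbf{6} (1978).
\bibitem[PV]{PV} M. Pimsner and D. Voiculescu, \emph{Exact sequences for $K$-groups and Ext-groups of certain cross-product C$^*$-algebras}, J. Operator Theory \textbf{4} (1980).
\bibitem[Qui]{Qui} D. Quillen, \emph{Rational homotopy theory}, Ann. of Math. \textbf{90} (1969).
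\bibitem[Rie]{Rie} M. A. Rieffel, \emph{C$^*$-algebras associated with irrational rotations}, Pacific J. Math. \textbf{93} (1981).
\bibitem[TWW]{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear C$^*$-algebras}, Ann. of Math. \textbf{185} (2017).
\bibitem[TW]{TW} A. S. Toms and W. Winter, \emph{Strongly self-absorbing C$^*$-algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007).
\bibitem[Win]{Win} W. Winter, \emph{Nuclear dimension and $\cZ$-stability of pure C$^*$-algebras}, Invent. Math. \textbf{187} (2012).
\end{thebibliography}

\end{document}
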